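\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newenvironment{rmk}{\begin{rem}\rm}{\end{rem}}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Absence of torsion in Legendrian contact homology]{Absence of torsion in Legendrian contact homology and in Weinstein four-manifolds}
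\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda$ be a Legendrian link in the standard contact $\R^3$. Its Chekanov--Eliashberg algebra can be defined over the integers, and the linearizations of this algebra may have torsion of any order. We prove that the homology of the algebra itself is torsion-free, when the signs come from the bounding spin structure. More generally, in any Weinstein four-manifold the Floer homology of a cocore with a Lagrangian disk or sphere is torsion-free, with or without wrapping. It follows that if the symplectic cohomology of a Weinstein four-manifold vanishes over $\Q$, then it vanishes in every characteristic.

The proofs rest on lifting finite-dimensional representations from characteristic $p$ to characteristic zero. We reduce a representation to a local system on a capped-off surface, whose orientation makes all signs cancel.
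\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Consider $\R^3$ with the contact form $dz-y\,dx$. A link $\Lambda\subset\R^3$ is \emph{Legendrian} if this form vanishes on it. The \emph{Chekanov--Eliashberg algebra} of $\Lambda$ is a differential graded algebra (DGA) which is generated by the Reeb chords of $\Lambda$, and whose differential counts holomorphic disks \cite{Che,Eli}. Its homology is the \emph{Legendrian contact homology} of $\Lambda$. Attaching Weinstein handles to the four-ball along $\Lambda$ gives a Weinstein four-manifold, and by the surgery formula of \cite{BEE} the DGA computes the wrapped Floer cohomology of the cocores of these handles.

Chekanov counted disks modulo $2$. The count was lifted to $\Z$ in \cite{ENS}, and for spin Legendrians of any dimension in \cite{EES}. Karlsson \cite{Kar} did the same for the maps induced by exact Lagrangian cobordisms. In her approach the boundary conditions are capped off, the spin structure orients the capped problems, and one verifies that the resulting signs cancel wherever they have to.

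Once a theory is defined over $\Z$, one may ask whether it has torsion. In high dimensions it does. Linearized contact homology has torsion in the examples of \cite{EES}, and Lagrangian disks with torsion in their Floer homology are the main tool of \cite{AS2,LS}. The symplectic cohomology of $T^*\mathbb{CP}^2$ vanishes over $\Q$ but not over $\Z_2$ \cite{Sei}. For knots in $\R^3$, Lipshitz and Ng \cite{LN} found torsion of any prescribed order in the linearized homology. The homology of the full algebra is much harder to compute, and is known for special families such as those in \cite{EtL,CS}. As far as we know, it has remained open whether it can have torsion. We prove that it cannot. We obtain this from a statement about Floer homology in arbitrary Weinstein four-manifolds.

The main step is a lifting theorem for arbitrary finite-dimensional representations of the DGA. We cut a representation in characteristic $p$ into smaller and smaller pieces, until what remains is a local system on an abstract oriented surface. After the boundary of this surface has been capped off, the signs cancel, and the representation lifts to characteristic zero. A Lagrangian sphere defines a rigid module over the DGA, and comparing two lifts of such a module rules out torsion.

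Several ingredients come from earlier work. We describe representations by flags of subcomplexes, as in \cite{STZ,NRSSZ}, and use the normal form of Barannikov \cite{Bar}. The analysis of a single crossing goes back to \cite{CP,HR}, and our sign computation extends a theorem of Leverson \cite{Lev} on augmentations. Representations of higher rank were related to parallel copies of the link in \cite{NR}, and surfaces arise from configurations of flags in a similar way in \cite{Mel}. Modules over the DGA associated to closed Lagrangians are studied in \cite{CDG}. The use of rigidity to exclude torsion is modeled on Crawley-Boevey's work on quivers \cite{CB}. What is new is an induction which keeps the monodromy of a representation exactly scalar, and its application to Floer homology.

\subsection{Organization of the paper}
Section \ref{sec:main} defines the DGA and states the results. In Section \ref{sec:flags} we translate representations into systems of flags. In Section \ref{sec:lift} we compute the signs and prove the lifting theorem. These two sections use only algebra. In Section \ref{sec:floer} we apply the lifting theorem to Floer homology and prove the remaining results.

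\section{Main results}\label{sec:main}
All gradings are by $\Z_2$. Throughout, $\F$ is an algebraically closed field of characteristic $p>0$, and $W$ is its ring of Witt vectors. By $\Or$ we mean the ring of integers in some finite extension of the fraction field of $W$. It is a discrete valuation ring of characteristic zero, with maximal ideal $\mm$ and residue field $\F$.

\subsection{Legendrian contact homology}\label{sec:dga}
After a Legendrian isotopy, the front of an oriented link $\Lambda$ is a plat. It then consists of $n$ left cusps, followed by $m$ crossings and then by $n$ right cusps. Let slice $i$, $0\le i\le m$, be a vertical line which has exactly $i$ crossings to its left and meets $N=2n$ strands. Number these strands from the top. The $i$-th crossing involves strands $k_i$ and $k_i+1$. The orientation gives a Maslov potential $\mu$ with values in $\Z_2$. Mark one right cusp on each component.

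The algebra $\A(\Lambda)$ is the path algebra over $\Z$ with an idempotent $e_c$ for each component $c$, a generator $q_i$ for each crossing, and an odd generator $x_l$ for each right cusp. If strands $k_i$ and $k_i+1$ of slice $i-1$ lie on $c$ and $c'$, then $q_i=e_cq_ie_{c'}$, and $|q_i|$ is the sum of the potentials of these strands. We have $x_l=ex_le$, where $e$ denotes the idempotent of the cusp in question.

Define elements $a^i_{j,l}$ for $j<l$ as follows. Put $a^0_{2l-1,2l}=e$, and let all other $a^0_{j,l}$ be zero. Writing $k=k_i$, $q=q_i$ and $a=a^{i-1}$, put
\begin{equation}\label{eq:rec}
\begin{aligned}
a^i_{j,k}&=a_{j,k+1}+a_{j,k}\,q, & a^i_{j,k+1}&=a_{j,k} && (j<k),\\
a^i_{k,l}&=a_{k+1,l}, & a^i_{k+1,l}&=a_{k,l}-(-1)^{|q|}q\,a_{k+1,l} && (l>k+1),
\end{aligned}
\end{equation}
together with $a^i_{k,k+1}=0$ and $a^i_{j,l}=a_{j,l}$ in the remaining cases. The differential is
\begin{equation}\label{eq:diff}
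\partial q_i=a^{i-1}_{k_i,k_i+1},\qquad \partial x_l=a^m_{2l-1,2l}\pm e,
\end{equation}
with the minus sign at the marked cusps and the plus sign at the others. This is the Chekanov--Eliashberg algebra in the bordered form of \cite{Siv,NRSSZ}, with each homology variable $t$ set equal to $-1$. This value corresponds to the spin structure on $\Lambda$ which bounds, see \cite{EN}. For a knot, $\A(\Lambda)\otimes\Z_2$ is Chekanov's original algebra.

\begin{thm}\label{thm:lch}
For every Legendrian link $\Lambda\subset\R^3$, the homology $H(\A(\Lambda))$ is a torsion-free abelian group. Consequently
\[
H(\A(\Lambda)\otimes K)\cong H(\A(\Lambda))\otimes K
\]
for every field $K$.
\end{thm}

A \emph{representation} of $\A(\Lambda)$ over a commutative ring $R$ consists of finitely generated free graded $R$-modules $V_c$, one for each component, and a graded ring homomorphism $\rho:\A(\Lambda)\to\End_R(\bigoplus V_c)$. We require that $\rho(e_c)$ is the projection onto $V_c$ and that $\rho\circ\partial=0$.

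\begin{thm}\label{thm:lift}
Every representation of $\A(\Lambda)$ over $\F$ is the reduction of a representation over some $\Or$.
\end{thm}

\begin{rmk}
Both theorems depend on the signs. For the standard unknot with $t=+1$, the algebra has one generator $x$ with $\partial x=2$. Its unit is then $2$-torsion in homology, and it has representations only in characteristic $2$.
\end{rmk}

\subsection{Weinstein four-manifolds}
Let $X$ be a Weinstein domain of dimension four. Lagrangians in $X$ are exact, and are either closed or have Legendrian boundary in $\partial X$. A Lagrangian disk is \emph{regular} if it is the cocore of a $2$-handle after a deformation of the Weinstein structure, see \cite[Proposition 2.3]{EGL}. We write $HF$ for Floer cohomology, $HW$ for wrapped Floer cohomology and $SH$ for symplectic cohomology, all without twisting by a background class.

\begin{thm}\label{thm:floer}
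Let $T\subset X$ be a regular Lagrangian disk, and let $L\subset X$ be any Lagrangian disk or sphere.
\begin{enumerate}
\item If $\partial L\cap\partial T=\emptyset$, then $HF(L,T;\Z)$ is a free abelian group. In particular, the dimension of $HF(L,T;K)$ is the same for all fields $K$.
\item The group $HW(L,T;\Z)$ is torsion-free. So is its partially wrapped version, for any stop disjoint from $\partial L\cup\partial T$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:sh}
If $SH(X;\Q)=0$, then $HW(T,T;\Z)=0$ for every cocore $T$, and $SH(X;K)=0$ for every field $K$.
\end{cor}

\begin{rmk}
Theorem \ref{thm:floer} fails in high dimensions by \cite{AS2,LS}, and Corollary \ref{cor:sh} fails in dimension eight by \cite{Sei}. Theorem \ref{thm:floer} also has no analogue for symplectic cohomology, since $SH(T^*S^2;\Z)$ has $2$-torsion.
\end{rmk}

\begin{rmk}
A torsion-free group may be $p$-divisible. Our results therefore do not show that vanishing in characteristic $p$ implies vanishing over $\Q$, and we make no claim about this converse.
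\end{rmk}

\section{Systems of flags}\label{sec:flags}
In this section and the next, $R$ is $\F$ or $\Or$. A \emph{complex} is a finitely generated free graded $R$-module $C$ with an odd differential $d$.

\subsection{Split flags}
A \emph{flag} of length $N$ in $C$ is a chain of graded submodules $0=F_0\subset\dots\subset F_N=C$ such that the quotients $\gr_j=F_j/F_{j-1}$ are free and
\[
dF_j\subset F_{j-1}.
\]
A \emph{splitting} of the flag is a graded decomposition
\[
C=\bigoplus_{a>b}\left(B_{ab}\oplus dB_{ab}\right),
\]
with $d$ injective on each $B_{ab}$, such that $F_j$ is the sum of the $B_{ab}$ with $a\le j$ and the $dB_{ab}$ with $b\le j$. The summand $B_{ab}\oplus dB_{ab}$ is a \emph{bar}. It has two \emph{ends}, the \emph{source} $B_{ab}$ at position $a$ and the \emph{target} $dB_{ab}$ at position $b$. The ends at position $j$ give a decomposition of $\gr_j$.

Over a field, every flag in an acyclic complex has a splitting, and the ranks of the $B_{ab}$ do not depend on the splitting \cite{Bar}. Over $\Or$ a splitting need not exist. If it does, we call the flag \emph{split}. A splitting over $\Or$ reduces to a splitting over $\F$, so a split flag and its reduction have bars of the same ranks.

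A position $j$ of a split flag is \emph{pure} if exactly one nonzero bar has an end at $j$. The flag is pure if all its positions are. The bars then define a \emph{pairing} $\pi$ of $\{1,\dots,N\}$, that is, an involution without fixed points. For paired positions $a>b$ there is an isomorphism
\[
\bar d:\gr_a\to\gr_b,
\]
obtained by applying $d$ to a representative $x$ with $dx\in F_b$. It does not depend on the representative or on the splitting.

\begin{lma}\label{lma:bars}
Fix a splitting, and let $\beta,\beta'$ be bars with ends $E,E'$ at positions $j,j'$, where $j'\in\{j-1,j\}$. Let their other ends be at positions $r,r'\notin\{j',j\}$. Assume that $r'$ comes strictly before $r$ in the list
\[
j+1,\dots,N,\,1,\dots,j'-1.
\]
Then every even map $\varphi:E\to E'$ extends to an even chain map $\Phi:\beta\to\beta'$ which sends the other end of $\beta$ into $F_{r-1}$.
\end{lma}

\begin{proof}
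If $j<r'<r$, then $E$ and $E'$ are targets, and we put $\Phi=d^{-1}\varphi d$ on the other end. If $r'<r<j'$, then they are sources, and we put $\Phi=d\varphi d^{-1}$ there. In the remaining case $r<j'$ and $r'>j$. Then $E$ is a source and $E'$ is a target, and we put $\Phi=0$ on $dE$.
\end{proof}

\subsection{Diagrams and flag systems}
We need a slight generalization of plats. A \emph{diagram} consists of a number $N$, a sequence $k_1,\dots,k_m\in\{1,\dots,N-1\}$, a left and a right pairing of $\{1,\dots,N\}$, and a potential $\mu$, to be specified shortly. Its \emph{positions} are the pairs $(i,j)$ with $0\le i\le m$ and $1\le j\le N$. Join $(i-1,j)$ to $(i,\sigma_i(j))$, where $\sigma_i$ transposes $k_i$ and $k_i+1$. Join the positions in slice $0$ according to the left pairing, and those in slice $m$ according to the right pairing. We call these last two kinds of edges left and right \emph{cusps}. The resulting graph is a union of circles, the \emph{components}. The potential is a $\Z_2$-valued function on the positions which changes along the cusps and along no other edges.

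For a component $c$, let $n_c$ be the number of its right cusps. Let $\nu_c$ be the number of its cusps, left or right, at which the position with the smaller index $j$ has odd potential. Put
\begin{equation}\label{eq:eps}
\epsilon_c=(-1)^{n_c+\nu_c-1}.
\end{equation}
Since $c$ has $2n_c$ cusps, $\epsilon_c$ does not change if a constant is added to $\mu$ on $c$.

\begin{defi}
A \emph{flag system} over $R$ on a diagram is a complex $C$ with flags $F^0,\dots,F^m$ of length $N$ satisfying {\rm(f1)}--{\rm(f3)} below. It is \emph{split} if all its flags are split.
\end{defi}

\begin{enumerate}
\item[(f1)] For $k=k_i$ we have $F^{i-1}_j=F^i_j$ when $j\ne k$, and $F^i_{k+1}/F^i_{k-1}$ is the direct sum of the images of $F^{i-1}_k$ and $F^i_k$.
\item[(f2)] The flags $F^0$ and $F^m$ are split. Their nonzero bars only join positions which are paired by the left and the right pairing, respectively.
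\end{enumerate}

By (f1) there are canonical isomorphisms $\gr^{i-1}_j\cong\gr^i_{\sigma_i(j)}$, and by (f2) there is an isomorphism $\bar d$ at each cusp. We refer to these maps and their inverses as \emph{transport}. Transport once around a component is its \emph{monodromy}, which is an even automorphism.

\begin{enumerate}
\item[(f3)] The monodromy of each component $c$ is $\epsilon_c\cdot\id$.
\end{enumerate}

Note that (f1) implies
\begin{equation}\label{eq:nobar}
dF^i_{k+1}\subset F^{i-1}_k\cap F^i_k=F^i_{k-1},\qquad k=k_i.
\end{equation}
A \emph{lift} of a flag system over $\F$ is a flag system over some $\Or$, together with an identification of its reduction with the given system.

\subsection{Representations as flag systems}
A plat determines a diagram, in which both pairings match $2l-1$ with $2l$.

\begin{prp}\label{prp:rep}
A representation $\rho$ of $\A(\Lambda)$ over $\F$ determines a flag system on the diagram of $\Lambda$. If this system has a lift over $\Or$, then so does $\rho$.
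\end{prp}

\begin{proof}
Let $C^i$ be the direct sum over $j$ of the spaces $V_c$, where $c$ is the component through $(i,j)$ and the parity is shifted by $\mu(i,j)$. Let $D^i$ be the strictly upper triangular odd endomorphism of $C^i$ with entries
\[
D^i_{j,l}=(-1)^{\mu(i,j)}\rho(a^i_{j,l}).
\]
For $k=k_i$, define an even isomorphism $g_i:C^i\to C^{i-1}$. It maps summand $k+1$ identically to summand $k$. It maps $v$ in summand $k$ to the sum of $v$ in summand $k+1$ and $\rho(q_i)v$ in summand $k$. On the other summands it is the identity.

The relation $\rho(\partial q_i)=0$ says that $D^{i-1}_{k,k+1}=0$. Given this, comparing entries shows that \eqref{eq:rec} is equivalent to $D^{i-1}g_i=g_iD^i$. Since $(D^0)^2=0$, the maps $g_i$ identify all $(C^i,D^i)$ with a single acyclic complex $C$. Let $F^i_j$ be the sum of the first $j$ summands of $C^i$. Then (f1) holds, and transport from one slice to the next is the identity of $V_c$.

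At the $l$-th left cusp, the entry of $D^0$ is $(-1)^{\mu(0,2l-1)}$. By \eqref{eq:diff}, the entry of $D^m$ at the $l$-th right cusp is $(-1)^{\mu(m,2l-1)}$ if the cusp is marked, and the negative of this otherwise. These entries are invertible, which gives (f2). Their product along $c$ is $\epsilon_c$, which gives (f3).

Now let $\tilde C,\tilde F^i$ be a lift. Choose free graded lifts $\tilde V_c$ of the $V_c$. Identify $\tilde V_c$ with one graded piece on $c$, lifting the given identification. Extend this along $c$ so that transport is the identity between slices and has the above values at the cusps. This is consistent by (f3).

Lift summand $2l$ of $C^0$ to a graded complement of $\tilde F^0_{2l-1}$ in $\tilde F^0_{2l}$, and use its image under $d$ as summand $2l-1$. This gives a decomposition of $\tilde C$ in which $d$ has the same matrix as $D^0$. Suppose inductively that $\tilde C$ has been decomposed compatibly with $\tilde F^{i-1}$. By (f1), the module $\tilde F^i_k$ is the sum of $\tilde F^i_{k-1}$ and the graph of a unique even map from summand $k+1$ to summand $k$. Call this map $\tilde\rho(q_i)$, and use the corresponding $g_i$ to define the next decomposition.

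By \eqref{eq:nobar} and the computation above, $\tilde\rho(\partial q_i)=0$, and the matrix of $d$ in the $i$-th decomposition has entries $(-1)^{\mu(i,j)}\tilde\rho(a^i_{j,l})$. The values of transport at the right cusps give $\tilde\rho(\partial x_l)=0$. The generators $x_l$ occur in no differential, so we may let $\tilde\rho(x_l)$ be any odd lift of $\rho(x_l)$. By construction $\tilde\rho$ reduces to $\rho$.
\end{proof}

\section{Orientations and lifting}\label{sec:lift}
This section is devoted to the following statement, which implies Theorem \ref{thm:lift}.

\begin{prp}\label{prp:lift}
Every flag system over $\F$ has a split lift.
\end{prp}

A component whose graded pieces vanish can be deleted from the diagram, along with the crossings on it. We therefore assume that all graded pieces are nonzero. We first treat systems in which every flag is pure and every graded piece is \emph{homogeneous}, meaning purely even or purely odd. The general case is then reduced to this one.

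\subsection{Crossings between pure flags}
Let $F$ be a pure flag over $R$ with pairing $\pi$, and assume that $\pi(k)\ne k+1$. Fix a splitting and write $E_j$ for the end at position $j$. The flags related to $F$ at position $k$ as in (f1) are the flags $F^\varphi$ given by
\[
F^\varphi_k=F_{k-1}\oplus\Gamma,\qquad\Gamma=\{y+\varphi y:y\in E_{k+1}\},
\]
where $\varphi:E_{k+1}\to E_k$ is an arbitrary even map. Call the crossing \emph{normal} if $\pi(k+1)$ comes before $\pi(k)$ in the list $k+2,\dots,N,1,\dots,k-1$. Let $\sigma$ transpose $k$ and $k+1$.

\begin{lma}\label{lma:cross}
The following hold.
\begin{enumerate}
\item[(a)] Suppose that $\varphi=0$ or that the crossing is not normal. Then $F^\varphi$ is split and pure with pairing $\sigma\pi\sigma$, and transport commutes with the maps $\bar d$.
\item[(b)] Suppose that the crossing is normal and $\varphi$ is invertible. Then $F^\varphi$ is split and pure with pairing $\pi$, and $\bar d$ is unchanged on the bars away from the crossing. In both flags, use $\bar d^{\pm1}$ to identify $\gr_k$ with $P=\gr_{\pi(k)}$ and $\gr_{k+1}$ with $Q=\gr_{\pi(k+1)}$. Then the two transport maps at the crossing are $\varphi:Q\to P$ and $-\varphi^{-1}:P\to Q$.
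\item[(c)] If $R=\F$ and $F^\varphi$ is pure, then {\rm(a)} or {\rm(b)} applies.
\end{enumerate}
\end{lma}

\begin{proof}
(a) If $\varphi=0$, the same splitting serves for $F^\varphi$. If the crossing is not normal, extend $\varphi$ to $\Phi$ by Lemma \ref{lma:bars}, and let $\Phi$ vanish on all other bars. Then $1+\Phi$ is an automorphism of $C$ which preserves $F$ and induces the identity on its graded pieces. It takes the flag with parameter $0$ to $F^\varphi$, so we are reduced to the first case.

(b) Put $a=\pi(k)$ and $b=\pi(k+1)$. There are three normal configurations, namely $k+1<b<a$, then $b<a<k$, and finally $a<k<k+1<b$. Keep the bar through $E_{k+1}$. Its end $E_{k+1}$ is a complement of $F^\varphi_k$ in $F_{k+1}$, because $\varphi$ is invertible. Replace the bar through $E_k$ by a bar through $\Gamma$. In the first configuration its other end is the preimage of $\Gamma$ in $E_a\oplus E_b$, and in the other two it is $d\Gamma$.

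In each configuration this other end agrees with $E_a$ modulo $F_{a-1}$, so we have a splitting of $F^\varphi$. Moreover, $y+\varphi y\in\Gamma$ corresponds to the same element of $P$ as $\varphi y\in E_k$ does. One transport map sends $y$ to $y+\varphi y$. The other sends $z\in E_k$ to its class modulo $F_k^\varphi$, which is the class of $-\varphi^{-1}z\in E_{k+1}$. This gives the stated formulas.

(c) Let the crossing be normal. Write $\varphi$ as the direct sum of an isomorphism and a zero map, decompose the two bars accordingly, and apply (b) and (a) to the pieces. Suppose that $\varphi\ne0$. If $\varphi$ has a kernel, then $F^\varphi$ has nonzero bars joining $b$ to both $k$ and $k+1$. If it has a cokernel, the same holds for $a$. In either case $F^\varphi$ is not pure.
\end{proof}

\subsection{Orientation of the capped surface}\label{sec:surface}
Consider a system over $\F$ with pure flags and homogeneous graded pieces. By \eqref{eq:nobar}, Lemma \ref{lma:cross} applies at each crossing. We call the crossings of type (b) \emph{switches}. Follow a bar from slice to slice, moving its ends along the diagram in case (a) and keeping their positions in case (b). This traces out an \emph{eye}, which consists of two paths from a left cusp to a right cusp.

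All graded pieces along an eye are identified with one vector space. Within a slice we use $\bar d$, and between slices we use an end which is not at the crossing. With these identifications every transport map is the identity, except at a switch $s$. There the two maps are $\varphi_s$ and $-\varphi_s^{-1}$. In particular, $\varphi_s$ does not depend on the choice of splitting.

Direct a position to the right if its graded piece is even, and to the left if it is odd. Since $\bar d$ is odd, this orients every component. Since $\varphi_s$ is even, the two strands at a switch have the same direction, so the boundary of each eye is oriented too. Take a disk for each eye and attach a band for each switch. We get an oriented surface whose boundary circles are the components of the diagram. Cap off each of these circles with a disk, and call the resulting closed oriented surface $\Sigma$. It has a cell decomposition with the eyes as vertices, the switches as edges and the components as faces.

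Put $\psi_s=\varphi_s$ if the switch $s$ is directed to the right, and $\psi_s=\varphi_s^{-1}$ otherwise. The oriented boundaries of the faces pass the edge $s$ twice, in opposite directions, and the transport maps at these passages are $\psi_s$ and $-\psi_s^{-1}$. Hence (f3) says that
\begin{equation}\label{eq:face}
w_c(\psi)=\eta_c\cdot\id,\qquad\eta_c=(-1)^{u_c}\epsilon_c,
\end{equation}
for every face $c$. Here $w_c(\psi)$ is the ordered product of the maps $\psi_s^{\pm1}$ along the boundary of $c$, and $u_c$ is the number of factors with exponent $-1$.

\begin{lma}\label{lma:sign}
There are signs $\delta_s\in\{\pm1\}$ such that, over any commutative ring, the equations \eqref{eq:face} are equivalent to the equations $w_c(\delta\psi)=\id$.
\end{lma}

\begin{proof}
We must show that the cellular $2$-cochain $\eta$ with values in $\{\pm1\}$ is a coboundary. Equivalently, the product of the $\eta_c$ over each connected component $\Sigma_0$ of $\Sigma$ must be $1$.

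Let $\Sigma_0$ have $v$ vertices, $e$ edges and $f$ faces. Summing over these faces, we have $\sum u_c=e$. Each eye contains one right cusp, so $\sum n_c=v$. On each component of the diagram, the parity of the graded pieces differs from $\mu$ by a constant. We may therefore use this parity in place of $\mu$ in \eqref{eq:eps}. The two paths of an eye never exchange their order, and each of them has constant parity. So the two cusps of an eye contribute equally, and $\sum\nu_c$ is even. Thus
\[
\prod_c\eta_c=(-1)^{e+v-f}=(-1)^{\chi(\Sigma_0)}=1,
\]
because $\Sigma_0$ is closed and oriented.
\end{proof}

In other words, the solutions of \eqref{eq:face} are the local systems on $\Sigma$.

\subsection{Lifting of pure systems}

\begin{lma}\label{lma:surf}
Let $\Sigma_g$ be a closed oriented surface of genus $g$. Every homomorphism $\pi_1(\Sigma_g)\to GL_r(\F)$ lifts to $GL_r(\Or)$ for some $\Or$.
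\end{lma}

\begin{proof}
Let $Y$ be the $W$-scheme of homomorphisms $\pi_1(\Sigma_g)\to GL_r$. A point of $Y(\F)$ lifts to some $\Or$ if it lies in the closure of the generic fiber, since this closure is flat and of finite type over $W$. The case $g=0$ is trivial. For $g=1$, the simultaneously diagonalizable pairs are dense among the commuting pairs of matrices over $\F$ \cite{MT}, and such pairs clearly lift.

For $g\ge2$, the special fiber of $Y$ has dimension $(2g-1)r^2+1$ by \cite{LiS}. On the other hand, $Y$ is the fiber over the identity of a morphism $GL_r^{2g}\to SL_r$ of smooth $W$-schemes. Each irreducible component of $Y$ through a point of $Y(\F)$ therefore has dimension at least $1+2gr^2-(r^2-1)$ at that point. So no component is contained in the special fiber.
\end{proof}

\begin{lma}\label{lma:pure}
A flag system over $\F$ with pure flags and homogeneous graded pieces has a split lift.
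\end{lma}

\begin{proof}
Choose bases for the vector spaces of the eyes. By Lemmas \ref{lma:sign} and \ref{lma:surf}, the matrices $\varphi_s$ have lifts $\tilde\varphi_s$ over some $\Or$ which satisfy \eqref{eq:face}.

Choose a splitting of $F^0$, and lift each of its bars, together with its basis, to a bar over $\Or$. This defines a complex $\tilde C$ with a split flag $\tilde F^0$. Assume that $\tilde F^{i-1}$ has been constructed and is split. Choose a splitting of it. In the reduction of this splitting, $F^i$ is described by a map $\varphi$. Lift $\varphi$ to $\tilde\varphi_s$ if the crossing is a switch $s$, to $0$ if $\varphi=0$, and to any even map in the remaining case, in which the crossing is not normal. By Lemma \ref{lma:cross} this defines a split lift $\tilde F^i$ of $F^i$ with the same pairing.

The flags $\tilde F^i$ satisfy (f1) and (f2). Transport for them is computed as in Section \ref{sec:surface}, with $\tilde\varphi_s$ in place of $\varphi_s$. So (f3) holds by \eqref{eq:face}.
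\end{proof}

\subsection{Refinement along a component}\label{sec:refine}
Consider a flag system over $\F$ and a component $c$. Let $V$ be the graded piece at some position of $c$, and let $V'\subset V$ be a graded subspace other than $0$ and $V$. Since the monodromy is scalar, transport carries $V'$ to a well-defined subspace at every position of $c$. Insert the preimages of these subspaces into the flags. Each position of $c$ is thereby divided into two halves.

At a crossing, write $F_{k+1}/F_{k-1}=Y\oplus Z$ as in (f1). Choose decompositions $Y=Y_1\oplus Y_2$ and $Z=Z_1\oplus Z_2$, where $Y_1$ and $Z_1$ are the transported subspaces. If a strand is not on $c$, we leave its summand undivided. The refined flags on the two sides of the crossing are given by the orderings
\[
Y_1,Y_2,Z_1,Z_2\qquad\text{and}\qquad Z_1,Z_2,Y_1,Y_2.
\]
Interpolate between them by adjacent transpositions, moving each $Z_b$ past each $Y_a$ exactly once. By \eqref{eq:nobar}, the intermediate chains are again flags.

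We obtain a flag system on a new diagram, which we call the \emph{refined system}. In the new diagram $c$ is replaced by two parallel components with the potential of $c$, carrying $V'$ and $V/V'$. At a cusp of $c$, first halves are paired with first halves and second with second. Both new components have the same numbers $n_c$ and $\nu_c$ as $c$, so (f3) holds.

\begin{lma}\label{lma:coarse}
Take a split lift of the refined system, and forget the inserted terms and the interpolating flags. The result is a sequence of split flags $\tilde F^i$ which lifts the original sequence and satisfies {\rm(f1)} and {\rm(f2)}. Condition {\rm(f3)} holds on all components other than $c$. Let $\tilde V'\subset\tilde V$ be the lifts of $V'\subset V$. The monodromy of $c$ on $\tilde V$ is $\epsilon_c(1+\varphi)$, where $\varphi$ is even, vanishes on $\tilde V'$, takes values in $\tilde V'$, and is zero modulo $\mm$.
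\end{lma}

\begin{proof}
Over $\F$, no nonzero bar of a refined flag joins the two halves of one original position. A split lift has bars of the same ranks. Hence $d\tilde F^i_j\subset\tilde F^i_{j-1}$, and a splitting of a refined flag is also a splitting of $\tilde F^i$. This gives (f2). It also shows that $\bar d$ at a cusp preserves the halves and induces the refined transport on them. The direct sum condition in (f1) holds modulo $\mm$, and therefore over $\Or$.

We next compare the two kinds of transport at a crossing. We claim that $\tilde F_{k+1}/\tilde F_{k-1}$ has a decomposition into summands $\tilde Y_a,\tilde Z_b$ whose orderings give all the lifted flags which lie over this crossing. Start with any decomposition adapted to the first of these flags. When $\tilde Z_b$ is moved past $\tilde Y_a$, the new flag is described by the graph of a map $\tilde Z_b\to\tilde Y_a$, and we replace $\tilde Z_b$ by this graph. This does not alter the earlier flags, since $\tilde Y_a$ precedes $\tilde Z_b$ in all of them. The claim follows.

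In such a decomposition, both kinds of transport are given by the identity maps of the summands. So transport for the flags $\tilde F^i$ preserves the halves and induces the refined transport on them. On undivided components the two agree. It remains to apply (f3) for the refined lift, and to note that the monodromy of $c$ reduces to $\epsilon_c$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lift}}
The error $\varphi$ in Lemma \ref{lma:coarse} cannot be avoided for a general subspace $V'$. We will choose $V'$ so that the error can be absorbed by an automorphism of the complex.

\begin{proof}[Proof of Proposition \ref{prp:lift}]
We use induction on $\sum_c(r_c-1)$, where $r_c$ is the dimension of the graded pieces on $c$. A refinement lowers this number by one, so we may assume that every refined system has a split lift. If all flags are pure and all graded pieces are homogeneous, then Lemma \ref{lma:pure} applies. This covers the case in which the sum is zero.

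Suppose that some graded piece $V$ is not homogeneous, and refine along its even part $V'$. Then $\tilde V'$ is even and $\tilde V/\tilde V'$ is odd. The even map $\varphi$ of Lemma \ref{lma:coarse} must vanish, so we have a split lift.

Suppose finally that a position $(i,j)$ is not pure. By (f2) we have $0<i<m$. Write $F=F^i$ and $V=\gr^i_j$. Among the nonzero bars with an end at $j$, consider the one whose other end $r'$ comes first in the list $j+1,\dots,N,1,\dots,j-1$. Let $V'\subset V$ be its end at $j$. This subspace does not depend on the splitting. Indeed, it is the image in $V$ of
\[
F_j\cap dF_{r'}\quad\text{if }r'>j,\qquad\qquad F_j\cap d^{-1}F_{r'}\quad\text{if }r'<j.
\]
Refine along $V'$, take a split lift, and let $\tilde F^0,\dots,\tilde F^m$ and $\varphi$ be as in Lemma \ref{lma:coarse}. Here we compute the monodromy by leaving $(i,j)$ towards the right.

Choose a splitting of the lifted refined flag in slice $i$, and regard it as a splitting of $\tilde F^i$. We claim that $\tilde V'$ is the end at $j$ of the bar $\beta'$ which joins $j$ to $r'$. Both submodules of $\tilde V$ are sums of ends of refined bars. Both reduce to $V'$, the second one because $V'$ is independent of the splitting. So they are sums of the same nonzero ends, which proves the claim.

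Apply Lemma \ref{lma:bars}, with $j'=j$, to each of the other nonzero bars which have an end at $j$. This extends $\varphi$ to an even chain map $\Phi$ from the sum of these bars to $\beta'$. Let $\Phi$ vanish on all remaining bars, including $\beta'$. Then $h=1+\Phi$ is an automorphism of $\tilde C$ which preserves $\tilde F^i$ and is the identity modulo $\mm$. It induces $1+\varphi$ on $\gr^i_j$ and the identity on the other graded pieces of $\tilde F^i$.

Replace $\tilde F^l$ by $h\tilde F^l$ for all $l>i$. The new flags are split, have the same reductions, and satisfy (f1) and (f2). Transport to the left of slice $i$ is unchanged. Consider an arc of the diagram which runs from $(i,j_1)$ to $(i,j_2)$ to the right of slice $i$. Its transport $\tau$ is replaced by
\[
\gr_{j_2}(h)\circ\tau\circ\gr_{j_1}(h)^{-1}.
\]
The position $(i,j)$ is an endpoint of exactly one such arc, and we traverse that arc starting from $(i,j)$. Hence the monodromy of $c$ becomes $\epsilon_c(1+\varphi)(1+\varphi)^{-1}=\epsilon_c$, and the other monodromies are unchanged. This is the required split lift.
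\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lift}]
Combine Propositions \ref{prp:rep} and \ref{prp:lift}.
\end{proof}

\section{Floer homology in Weinstein four-manifolds}\label{sec:floer}

\subsection{Rigid modules}
Write $\A=\A(\Lambda)$. This DGA is free over its idempotents on finitely many generators, and the differential of each generator involves only generators to its left. We use two standard consequences.

First, a DG-module structure over $\A$ can be transferred along a homotopy equivalence of the underlying complexes, without changing the quasi-isomorphism class of the module. Homological perturbation gives an $A_\infty$-module structure, and this can be made strict on the same complex since $\A$ is cofibrant.

Second, $\A$ has a two-step bimodule resolution, with one summand for each idempotent and one for each generator. So if $M$ and $M'$ are DG-modules over $\A\otimes R$ which are finitely generated and free over $R$, then $\RHom(M,M')$ is computed by a finitely generated free complex, compatibly with base change.

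\begin{prp}\label{prp:rigid}
Let $M$ be a DG-module over $\A$ which is free as an abelian group and has finitely generated homology. Suppose that
\[
\Ext^{\mathrm{odd}}_{\A\otimes\F}(M\otimes\F,M\otimes\F)=0.
\]
Then $H(M)$ has no $p$-torsion.
\end{prp}

\begin{proof}
Each complex $e_cM\otimes W$ is homotopy equivalent to a finitely generated free complex $V_c$ whose differential is divisible by $p$. Transfer the module structure to $V=\bigoplus V_c$, and let $d_V$ be the differential of $V$. The reduction $\bar V=V\otimes\F$ has zero differential, so it is a representation in the sense of Section \ref{sec:dga}. By Theorem \ref{thm:lift}, it is also the reduction of a representation $V'$ over some $\Or$. We regard $V'$ as a DG-module with zero differential.

Consider the finitely generated free complex $E=\RHom(V\otimes\Or,V')$. The cohomology of $E\otimes\F$ is $\Ext(\bar V,\bar V)$, which is even. After splitting off a contractible summand we may assume that the differential of $E$ is zero modulo $\mm$. Then $E$ is even, so its differential vanishes, and $H(E)\to H(E\otimes\F)$ is surjective.

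Thus the identity of $\bar V$ lifts to a morphism $V\otimes\Or\to V'$ in the derived category. Let $f$ be its underlying chain map. Modulo $\mm$ it is homotopic to the identity, and hence equal to the identity, since $\bar V$ has zero differential. So $f$ is an isomorphism of complexes, and $d_V=0$. It follows that $H(M)\otimes W\cong V$ is free over $W$.
\end{proof}

\subsection{Results from Floer theory}\label{sec:quoted}
Let $X_\Lambda$ be the Weinstein domain obtained by attaching $2$-handles to the standard ball along $\Lambda\subset\R^3\subset S^3$, and let $T_c$ be their cocores. We use the wrapped Fukaya category over $\Z$, with oriented spin Lagrangians as objects, and the following known results.

\begin{enumerate}
\item[(w1)] The endomorphism $A_\infty$-algebra of $\bigoplus_cT_c$ in the wrapped Fukaya category of $X_\Lambda$ is quasi-isomorphic to $\A(\Lambda)$, compatibly with the idempotents. This is the surgery formula \cite{BEE,Ekh,EL}. See \cite{EN} for the signs in dimension four.
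\item[(w2)] Every object of the wrapped Fukaya category of a Weinstein domain is isomorphic to a twisted complex of cocores \cite{CDGG,GPS2}. Over a field, symplectic cohomology is isomorphic to the Hochschild homology of this category \cite{Gan,CDGG}.
\item[(w3)] The group $HW(L,T)$ is the direct limit of the groups $HF(L^w,T)$, where $L^w$ runs through a cofinal sequence of positive isotopies of $L$ with $\partial L^w\cap\partial T=\emptyset$. The partially wrapped group is obtained by using isotopies which avoid the stop \cite{GPS1,GPS2}.
\item[(w4)] Let $X\subset X'$ be a Liouville subdomain, and let $L',T'\subset X'$ be Lagrangians. Suppose that outside the interior of $X$ they are disjoint and the Liouville form vanishes on them. Then $HF(L',T')\cong HF(L'\cap X,T'\cap X)$, since no holomorphic strip leaves $X$ \cite[Lemma 7.2]{AS1}.
\end{enumerate}

\begin{rmk}
The surgery formula is usually stated over a field. The comparison map is a signed count of rigid disks, oriented by capping as in \cite{EES,Kar}. It is triangular with respect to the action, with diagonal entries $\pm1$. So it is a quasi-isomorphism over $\Z$, and (w1) is meant in this form.
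\end{rmk}

\subsection{Proof of Theorem \ref{thm:floer} and Theorem \ref{thm:lch}}

\begin{lma}\label{lma:sphere}
If $S\subset X_\Lambda$ is a Lagrangian sphere, then $HF(S,T_c;\Z)$ is free for every $c$.
\end{lma}

\begin{proof}
Since $S$ is closed, its wrapped and unwrapped Floer groups agree and are finitely generated. The complexes
\[
\bigoplus_c\hom(S,T_c)\qquad\text{and}\qquad\bigoplus_c\hom(T_c,S)
\]
are modules over the endomorphism algebra of the cocores, one from each side. By Poincar\'e duality, the cohomology of one is free if and only if that of the other is. By (w1), one of them gives a left DG-module $M$ over $\A(\Lambda)$, which we may take to be free as an abelian group.

By (w2) and the Yoneda lemma,
\[
\Ext_{\A\otimes\F}(M\otimes\F,M\otimes\F)\cong HF(S,S;\F)\cong H^*(S^2;\F).
\]
This is concentrated in even degree. So Proposition \ref{prp:rigid} applies for every prime $p$, and $H(M)$ is free.
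\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:floer}]
We reduce (1) to Lemma \ref{lma:sphere}. We may assume that $X$ is connected. After a deformation we may also assume that $X$ has a single $0$-handle, and that $T$ is the cocore of a $2$-handle.

If $L$ is a disk, perturb it so that $\partial L$ misses all belt circles, and attach a Weinstein $2$-handle along $\partial L$. The union of $L$ and the core of the new handle is a Lagrangian sphere $S$. If $L$ is a sphere, put $S=L$. In both cases we have a domain obtained from the union $X_0$ of the $0$- and $1$-handles by attaching $2$-handles along a Legendrian link $\Lambda_0\subset\partial X_0$, and $T$ is one of its cocores.

For each $1$-handle, choose a Legendrian knot in $\partial X_0$ which passes once over this handle and misses the other $1$-handles. Take these knots disjoint from each other and from $\Lambda_0$, and attach $2$-handles along them as well. The new handles cancel the $1$-handles, so that their union with $X_0$ is Weinstein homotopic to the standard ball \cite[Proposition 12.22]{CE}. The link $\Lambda_0$ becomes a Legendrian link $\Lambda$ in the boundary of this ball. Hence the enlarged domain is deformation equivalent to $X_\Lambda$, and the cylindrical extension of $T$ becomes a cocore $T_c$. By (w4) and the invariance of Floer cohomology,
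\[
HF(L,T;\Z)\cong HF(S,T_c;\Z),
\]
and this group is free by Lemma \ref{lma:sphere}. The statement about fields follows from the universal coefficient theorem.

For (2), note that each $L^w$ in (w3) is again a Lagrangian disk or sphere. By (1), the group $HW(L,T;\Z)$ is a direct limit of torsion-free groups, and is therefore torsion-free. The same argument applies in the presence of a stop.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lch}]
By (w1), the group $H(\A(\Lambda))$ is the direct sum of the groups $HW(T_c,T_{c'};\Z)$, which are torsion-free by Theorem \ref{thm:floer}. Since $\A(\Lambda)$ is a complex of free abelian groups, the second statement follows from the universal coefficient theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sh}]
Let $T$ be a cocore. The group $HW(T,T;\Z)\otimes\Q$ is a unital module over $SH(X;\Q)$, so it vanishes. By Theorem \ref{thm:floer} we get $HW(T,T;\Z)=0$, and hence $HW(T,T;K)=0$ for every field $K$. Thus all cocores are zero objects over $K$, and $SH(X;K)=0$ by (w2).
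\end{proof}

\subsection{A remark on sign conventions}
The values of the signs $\epsilon_c$ are used only in Lemma \ref{lma:sign}. In its proof the numbers $\nu_c$ cancel among themselves, so the argument is unchanged if they are omitted from \eqref{eq:eps}. For a plat, $\nu_c$ is congruent modulo $2$ to the rotation number $\operatorname{rot}(c)$. Hence Theorem \ref{thm:lift} and Proposition \ref{prp:rigid} also hold if the homology variable of each component is set to $-(-1)^{\operatorname{rot}(c)}$. This amounts to twisting the signs by the class $w_2(X_\Lambda)$. The example of the unknot shows that an arbitrary twist is not allowed.

\end{document}
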